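\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CN}{{\mathcal N}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\DA}{{\mathbb A}}
\newcommand{\DF}{{\mathbb F}}
\newcommand{\DP}{{\mathbb P}}
\newcommand{\DQ}{{\mathbb Q}}
\newcommand{\DV}{{\mathbb V}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\ph}{{}^p h}

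\begin{document}

\title{Decomposition numbers and polynomial space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that computing the decomposition numbers of the symmetric groups, or of the general linear groups, is a complete problem for polynomial space. This holds even for their parity. Hence, unless $\PSPACE=\PP$, neither these numbers nor the characters of the simple modules of $\GL_n$ admit a combinatorial formula valid for all primes, even if signs are allowed. For $p$-Kazhdan--Lusztig polynomials of permutations we prove hardness for each fixed prime. The proof uses a matrix that coincides with the contravariant form of type $A_2$, with the coefficients of the commutation relations treated as variables. Tensor products of such forms can encode any computation in polynomial space, and we realize them as intersection forms of Schubert varieties.
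\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $\lambda$ and $\mu$ be partitions of $d$. We write $\Delta(\lambda)$ and $L(\lambda)$ for the Weyl module and the simple module of $\GL_n$ in characteristic $p$, where $n$ is at least the number of parts. We write $S^\lambda$ for the Specht module of the symmetric group $S_d$ and, if $\mu$ is $p$-regular, $D^\mu$ for the simple module. The basic open problem about these modules is to find a formula for the {\em decomposition numbers} $[\Delta(\lambda):L(\mu)]$ and $[S^\lambda:D^\mu]$.

Lusztig \cite{L} and James \cite{J2} proposed answers for $p$ not too small, the latter for $d<p^2$. Williamson \cite{W1} showed that they fail in the expected ranges (see also \cite{Sp}). This left open whether some other combinatorial rule, depending on $p$, gives the correct numbers. We answer this question by determining their computational complexity. The input $(p,\lambda,\mu)$ is always written in unary.

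\begin{theoremA}
The numbers $[S^\lambda:D^\mu]$ and $[\Delta(\lambda):L(\mu)]$ can be computed in polynomial space. Both of the following problems are $\PSPACE$-complete under polynomial time many-one reductions.
\begin{enumerate}
\item Given $p,\lambda,\mu$, decide whether $[S^\lambda:D^\mu]$ is odd.
\item Given $p,\lambda,\mu$ with $d<p^2$, decide whether $[\Delta(\lambda):L(\mu)]$ is odd.
\end{enumerate}
\end{theoremA}

The usual formal meaning of a combinatorial formula with signs is membership in the class $\GapP$ (cf.~\cite{FFK,P}). A function lies in $\GapP$ if it is a signed count of objects of polynomial size, where the objects and their signs can be recognized in polynomial time. Kostka numbers, Kronecker coefficients and the ordinary characters of $S_d$ are examples. The class is closed under sums with exponentially many terms and products with polynomially many factors.

\begin{theoremB}
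If one of the functions
$$
[S^\lambda:D^\mu],\qquad [\Delta(\lambda):L(\mu)],\qquad \dim L(\lambda)_\mu
$$
of $(p,\lambda,\mu)$ lies in $\GapP$, then $\PSPACE=\PP$. In particular, the counting hierarchy then collapses.
\end{theoremB}

Some complexity hypothesis is needed to exclude a formula, since $\mathsf P=\PSPACE$ would make all three functions computable in polynomial time.

Our basic matrix also arises in the setting of Fiebig \cite{F}. He constructs simple modules and their contravariant forms weight by weight from the commutation relations between $E$- and $F$-operators alone, and he observes that the coefficients in these relations may be chosen freely. In type $A_2$, on the weight space $\lambda-\alpha-\beta$, this freedom yields the Gram matrix
$$
G(s,b,c)=\begin{pmatrix} c(b+s)&bc\\ bc&b(c+s)\end{pmatrix}
$$
with arbitrary $s,b,c$. We take a tensor product of $m$ such matrices in independent variables, multiply it by a product of linear forms, and extract the coefficient of one monomial. The data for this are called a {\em network} $\CN$ (Definition \ref{def-net}), and the result is an integer matrix $M(\CN)$ indexed by $\{0,1\}^m$.

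Let us call an integer matrix indexed by $\{0,1\}^m$ {\em local} if it is symmetric and its entry at $(z,z')$ vanishes whenever $z$ and $z'$ differ in more than one place.

\begin{theoremC}
Let $M$ be a local matrix whose entries are computed by a Boolean circuit of size $n\ge m$, and let $p$ be a prime. In time polynomial in $n$ and $p$ one can construct a network $\CN$ of size at most $n^{O(1)}\log_2p$ with $M(\CN)\equiv M\pmod p$.
\end{theoremC}

We then realize every network in a flag variety, where the variables become Chern classes. For $x,w\in S_N$ let $h_{x,w}$ be the value at $1$ of the Kazhdan--Lusztig polynomial, and let $\ph_{x,w}$ be the value at $1$ of the $p$-Kazhdan--Lusztig polynomial.

\begin{theoremD}
From a network $\CN$ of size $N$ one can compute in polynomial time two permutations $x,w\in S_N$ such that $h_{x,w}$ is even and, for every prime $p$,
$$
\ph_{x,w}=h_{x,w}+\corank_{\DF_p}M(\CN).
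$$
\end{theoremD}

The corank of a local matrix can record the outcome of any computation in polynomial space. So the parity of $\ph_{x,w}$ is $\PSPACE$-hard {\em for each fixed prime} $p$ (Theorem \ref{thm-hard}). Results of Soergel and Erdmann then give Theorem A. That last step needs $p>N$, so in Theorems A and B the prime is part of the input. We do not prove these two theorems for a fixed prime.

The closest earlier work is that of Williamson \cite{W1,W2} and He--Williamson \cite{HW}. The counterexamples in \cite{W1} come from intersection forms of size $1\times1$, which \cite{W2} computes as Euler numbers. We use the same principle. The new points are that our forms have exponential size, that they can be prescribed modulo $p$, and that no other stratum contributes. The use of maps of rank one goes back to the example of Kashiwara and Saito \cite{KS}. The formulas of Riche and Williamson \cite{RW} express modular characters through $p$-Kazhdan--Lusztig polynomials, and our results show that the linear algebra in the definition of these polynomials cannot be replaced by counting unless $\PSPACE=\PP$. For ordinary characters of $S_d$, hardness at the level of counting classes was proved in \cite{IPP}. We know of no earlier determination of the complexity in the modular case.

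\subsection*{Notational conventions}
Each variable $v$ comes with a positive integer $d(v)$, its {\em capacity}. For a polynomial $P$ we write $\int_vP$ for the coefficient of $v^{d(v)}$, and $\int P$ for the result of doing this for all variables. For matrices this is applied to each entry. We write $[\mathcal S]$ for $1$ if the statement $\mathcal S$ holds and for $0$ otherwise, and $|z|$ for the number of ones in $z\in\{0,1\}^m$. All varieties are complex.

\section{Contravariant forms with variable coefficients}\label{sec-forms}

In this section we derive the matrix $G$, define networks and prove Theorem C.

\subsection{The form in type $A_2$}\label{subsec-A2}
The objects studied in \cite{F} are spaces graded by a weight lattice, with operators $E_{\alpha,n}$ and $F_{\alpha,n}$ of degrees $\pm n\alpha$ for simple roots $\alpha$. The operators $E_{\alpha,m}$ and $F_{\beta,n}$ commute for $\alpha\ne\beta$. On each weight space, $E_{\alpha,m}F_{\alpha,n}$ is a prescribed linear combination of the $F_{\alpha,n-r}E_{\alpha,m-r}$, $r\ge0$, in which the term $r=0$ has coefficient $1$. For any choice of these coefficients that is symmetric in $m$ and $n$, there is a simple object of highest weight $\lambda$. It is spanned by the $F$-monomials applied to a highest weight vector $u$, and it has a non-degenerate symmetric form for which $E_{\alpha,n}$ and $F_{\alpha,n}$ are adjoint \cite[Sections 2 and 3]{F}.

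Let $\alpha,\beta$ be the simple roots of $A_2$, and omit the index $n=1$. Choose the coefficients so that $[E_\alpha,F_\alpha]$ acts by $b$ in weight $\lambda$ and by $b+s$ in weight $\lambda-\beta$, while $[E_\beta,F_\beta]$ acts by $c$ in weight $\lambda$ and by $c+s$ in weight $\lambda-\alpha$. If $(u,u)=1$, then the Gram matrix of $F_\alpha F_\beta u$ and $F_\beta F_\alpha u$ is $G(s,b,c)$. We index its rows and columns by $0$ and $1$.

Now let $a,a',b,c$ be variables of capacity $2$ and set $G=G(a+a',b,c)$. Put
$$
\theta_{00}=aa'^2b^2c,\quad \theta_{11}=aa'^2bc^2,\quad \theta_{01}=a^2a'^2bc-\theta_{00}-\theta_{11},\quad\theta_{10}=0.
$$
Reading off the coefficients of $ac$, $ab$ and $bc$ in $G$ gives
\begin{equation}\label{eqn-dual}
\int\theta_{00}G=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
\int\theta_{11}G=\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad
\int\theta_{01}G=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
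\end{equation}
So with free coefficients this single form produces all symmetric $2\times 2$ matrices.

\subsection{Networks}
\begin{definition}\label{def-net}
A {\em network} $\CN$ consists of an integer $m\ge1$, a finite set of variables with capacities, and a finite family of linear forms in these variables. Each variable is either {\em principal} or {\em auxiliary}. Among the principal variables there are $4m$ distinct ones $a_j,a'_j,b_j,c_j$ ($1\le j\le m$) of capacity $2$. The auxiliary variables have capacity $1$ and are totally ordered. We require the following.
\begin{enumerate}
\item[(N1)] Each form $f$ is a sum of $n(f)\ge2$ distinct variables. The number of forms is $\sum_vd(v)-2m$.
\item[(N2)] To each auxiliary variable $y$ is assigned a form $f_y$ that contains $y$, and whose other variables are principal or precede $y$. Each of the remaining forms contains all principal variables.
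\item[(N3)] Each auxiliary variable $y$ occurs in a form other than $f_y$.
\end{enumerate}
With $G_j=G(a_j+a_j',b_j,c_j)$ and $\mathbf G=G_1\otimes\dots\otimes G_m$ we set
$$
M(\CN)=\int\Bigl(\prod_ff\Bigr)\mathbf G.
$$
The {\em size} of $\CN$ is $N=5m+\sum_v(d(v)+1)+3\sum_fn(f)$.
\end{definition}

\subsection{Coefficient identities}
Part (2) of the next lemma is Valiant's expression of a path sum as a permanent \cite{V}. Part (3) is in the spirit of \cite{Sh}.

\begin{lemma}\label{lem-ident}
\begin{enumerate}
\item If $P$ has degree at most $D=d(t)$ in $t$, then
$$
P|_{t=0}+P|_{t=1}=\int_tP\cdot\Bigl(t^D+\sum_{i=0}^Dt^i\Bigr).
$$
\item Consider an acyclic directed multigraph with $k+1$ vertices, two distinct vertices $o,o'$, and edge labels $\xi_e$ in a commutative ring. Let $h$ be an element of this ring. Let $y_u$, $u\ne o$, be variables of capacity $1$, and set $y_o=0$. Then
$$
\int_{y}\prod_{u\ne o'}\Bigl(hy_u+\sum_{e\colon u\to u'}\xi_ey_{u'}\Bigr)=\sum_\gamma h^{k-\operatorname{length}(\gamma)}\prod_{e\in\gamma}\xi_e,
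$$
where $\int_y$ refers to all $y_u$, and $\gamma$ runs through the paths from $o$ to $o'$.
\item Let $Q$ be a sum of $r\ge1$ products of two linear forms over $\DF_p$, and let $t$ be a new variable of capacity $11r-2$. Then $Q=\int_t\prod_{i=1}^{11r}(t+l_i)$ for explicit linear forms $l_i$ not involving $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the summand $t^D$ picks out the constant term of $P$, and the other summand picks out the sum of all coefficients.

In (2) we have to choose one term from each of the $k$ factors, using each $y_u$ once. The factor of $o$ must choose an edge. If this edge ends in $u\ne o'$, then $y_u$ is used, so the factor of $u$ must choose an edge as well. Continuing, we obtain a path from $o$ to $o'$. The choices of the remaining factors permute the remaining vertices. As there are no cycles, each of these factors chooses $hy_u$.

In (3) the right hand side is the elementary symmetric function $e_2(l_1,\dots,l_{11r})$. On tuples with sum zero, $e_2$ is additive under concatenation. So it suffices to treat one product $ll'$ by such a tuple. Choose $i,j\in\DF_p$ with $i^2+j^2=-1$. The tuple $(l,-l',l'-l)$ gives $ll'-l^2-l'^2$, and the eight forms $\pm il,\pm jl,\pm il',\pm jl'$ give $l^2+l'^2$.
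\end{proof}

\subsection{Construction of a network}
\begin{proof}[Proof of Theorem C]
We first write $M=\int\Phi\,\mathbf G$ for a polynomial $\Phi$. Then we simplify $\Phi$ in four steps, at the price of new variables. Let $\theta^{(j)}$ denote the polynomials of Section \ref{subsec-A2} in the variables with index $j$, and set
$$
\Phi=\sum_{z,z'\in\{0,1\}^m}M_{z,z'}\prod_j\theta^{(j)}_{z_jz'_j}.
$$
Since $M$ is local, (\ref{eqn-dual}) gives $\int\Phi\,\mathbf G=M$.

{\em Step 1: a short formula.} We may assume that the circuit consists of NAND gates, and that it returns $M_{z,z'}$ as a difference of two binary numbers. Introduce a variable for each of its inputs $z_j,z'_j$ and for each gate. Let $\Theta$ be the product of the following factors:
\begin{itemize}
\item $1-(t-1+t't'')^2$ for each gate $t$ with inputs $t',t''$,
\item the integer linear combination of output gates that gives $M_{z,z'}$,
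\item $(1-z_j)(1-z_j')\theta^{(j)}_{00}+z_jz_j'\theta^{(j)}_{11}+(1-z_j)z_j'\theta^{(j)}_{01}$ for each $j$.
\end{itemize}
On values in $\{0,1\}$ the first kind of factor is $1$ if the gate is evaluated correctly, and $0$ otherwise. So $\Phi$ is the sum of $\Theta$ over all such values of the new variables. Lemma \ref{lem-ident}(1) turns this into $M=\int\Theta'\mathbf G$, where $\Theta'$ is given by an arithmetic formula of polynomial size and all capacities are polynomially bounded. Only the homogeneous component of $\Theta'$ of degree $D=\sum_vd(v)-2m$ contributes.

{\em Step 2: quadratic forms.} Replace sums by parallel composition and products by composition in series. This writes $\Theta'$ as the path sum of an acyclic graph whose edges are labelled by variables and integers. Add isolated vertices until the graph has $k+1$ vertices with $k>D$. Let $h$ be a new variable of capacity $k-D$, and multiply each integer label by $h$. The right hand side of Lemma \ref{lem-ident}(2) is then the homogenization of $\Theta'$ in degree $k$, and $\int_h$ extracts the component of $\Theta'$ of degree $D$. So we can replace $\Theta'$ by a product of $k$ quadratic forms. The capacities now add up to $2k+2m$.

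{\em Step 3: linear forms.} Reduce modulo $p$ and apply Lemma \ref{lem-ident}(3) to each quadratic form. We obtain $M\equiv\int(\prod l)\mathbf G$ for a family of $\sum_vd(v)-2m$ linear forms $l$ over $\DF_p$. Declare all variables introduced so far to be principal. The sum of their capacities is at most $n^{O(1)}$, independently of $p$.

{\em Step 4: coefficients $0$ and $1$.} We treat each $l$ separately. Lift it to $\sum_v\gamma_vv$ with $1\le\gamma_v\le p$, where $v$ runs through all principal variables. For each $v$ with $\gamma_v>1$ write $\gamma_v-1=\sum_{i\in I}2^i$ and $r=\max I$. Introduce auxiliary variables $y_0<y_0'<y_1<y_1'<\dots<y_r$, depending on $l$ and $v$, with the forms
$$
f_{y_0}=y_0+v,\qquad f_{y'_i}=y_i'+y_i,\qquad f_{y_{i+1}}=y_{i+1}+y_i+y_i'.
$$
Replace $l$ by the sum of all principal variables and of all $y_i$ with $i\in I$, taken for all $v$.

The integral of the product of these forms over the auxiliary variables is a path sum, as in the proof of Lemma \ref{lem-ident}(2). A path starts at the form replacing $l$, passes from each auxiliary $y$ to another variable of $f_y$, and contributes the principal variable at which it ends. There are $2^i$ paths from $y_i$ to $v$. So the integral is $\sum_v\gamma_vv$.

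Each auxiliary variable adds one form and one unit of capacity, so (N1) holds. Conditions (N2) and (N3) hold by construction, and the size has the stated bound.
\end{proof}

\section{Spaces with operators of rank one}

To a network we now attach a proper map $\pi$ from a smooth variety to a vector space. Up to signs, the intersection form on $\pi^{-1}(0)$ will be $M(\CN)$, and $\pi$ will be small away from $0$.

\subsection{A fourfold}
Let $U,A,B$ be vector spaces of dimensions $3,1,1$. Let $T$ be the variety of tuples $(\tau,K,H,W)$, where $\tau\in\Hom(U,A)$ and
$$
K\subset U,\qquad H\subset A\oplus B,\qquad W\subset U\oplus B
$$
are hyperplanes with $\tau(K)=0$, $K\subset W$ and $(\tau\oplus\operatorname{id}_B)(W)\subset H$. Let $\kappa,\eta,\omega$ be the first Chern classes of the quotient line bundles by $K,H,W$.

Locally over the plane $\DP^2$ of all $K$ we have a coordinate $t$ for $\tau$, and homogeneous coordinates $[w_0:w_1]$ for $W/K\subset U/K\oplus B$ and $[h_0:h_1]$ for $H$. In these, $T$ is given by
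\begin{equation}\label{eqn-T}
tw_0h_1=w_1h_0.
\end{equation}
So $T$ is smooth and irreducible of dimension $4$. The zero divisor of $\tau$ is $D_0+D_1$ with
$$
D_0=\{\tau=0,\ H=B\},\qquad D_1=\{\tau=0,\ W=U\}.
$$
These are $\DP^1$-bundles over $\DP^2$ that meet transversally along a section.

\begin{lemma}\label{lem-G}
For indeterminates $a,a',b,c$ and $i,i'\in\{0,1\}$ we have
$$
\int_{D_i}[D_{i'}](\kappa+a)(\kappa+a')(\omega+b)(\eta+c)=(-1)^{i+i'+1}G(a+a',b,c)_{ii'}.
$$
\end{lemma}

\begin{proof}
Put $s=a+a'$. The part of the product of the four linear factors that is quadratic in the Chern classes is
$$
bc\,\kappa^2+sc\,\kappa\omega+sb\,\kappa\eta+aa'\omega\eta.
$$
The class $\eta$ vanishes on $D_0$, and $\omega$ vanishes on $D_1$. So for $i\ne i'$ the integral is $bc$. As $\tau$ is a section of $\Hom(U/K,A)$, we have $[D_0]+[D_1]=-\kappa$. Moreover, $\kappa^3=0$ and $\int_{D_0}\kappa^2\omega=\int_{D_1}\kappa^2\eta=1$. So the integral is $-sc-bc$ for $i=i'=0$, and $-sb-bc$ for $i=i'=1$.
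\end{proof}

Consider the pairs of points of $T$ with the same $\tau$. We divide them into parts according to whether $\tau=0$ and to which of the equations $K=K'$, $H=H'$, $W=W'$ hold.

\begin{lemma}\label{lem-pairs}
Let $Q$ be one of these parts.
\begin{enumerate}
\item We have $\dim Q\le6$, and equality implies $\tau=0$.
\item The number $\dim Q+2[K=K']+[H=H']+[W=W']$ is at most $8$, and equality implies that $Q$ lies in the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear on the diagonal, so suppose that one of the three equations fails. If $\tau\ne0$, then $K=K'$, and $H$ and $W$ determine each other by (\ref{eqn-T}). So $H\ne H'$, $W\ne W'$ and $\dim Q=5$. If $\tau=0$ and $K=K'$, then $\dim Q\le4$. If $\tau=0$ and $K\ne K'$, then $\dim Q\le6$. In these cases the number in (2) is at most $7$, except possibly if $K\ne K'$, $H=H'$ and $W=W'$. But then $W=K+K'=U$, so $\dim Q\le5$.
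\end{proof}

\subsection{The variety of a network}
Fix a network $\CN$. We choose the following vector spaces, each of which carries a varying {\em distinguished subspace}:
\begin{itemize}
\item for each variable $v$, a space $V_v$ of dimension $d(v)+1$ with a line $l_v$,
\item for each form $f$, a space $R_f$ of dimension $n(f)$ with a hyperplane $K_f$,
\item for each variable $v$ occurring in $f$, a plane $C_{f,v}$ with a line $l_{f,v}$.
\end{itemize}
We also take $m$ copies $T_j$ of $T$, built on spaces $U_j,A_j,B_j$. The distinguished subspaces of $U_j$, $A_j\oplus B_j$ and $U_j\oplus B_j$ are $K_j$, $H_j$ and $W_j$. Let $P$ be the product of the projective spaces that parametrize the $l_v$, $K_f$ and $l_{f,v}$.

The {\em arrows} of $\CN$ are
\begin{gather*}
R_f\to C_{f,v},\qquad C_{f,v}\to V_v,\\
U_j\to V_{a_j},\quad U_j\to V_{a_j'},\quad U_j\oplus B_j\to V_{b_j},\quad A_j\oplus B_j\to V_{c_j}.
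\end{gather*}
The distinguished subspace of each source is a hyperplane, and that of each target is a line. So each arrow defines a line bundle on $P\times\prod_jT_j$, consisting of the maps that kill the hyperplane and take values in the line. Let $Y$ be the total space of the sum of these line bundles. It is smooth and irreducible.

Let $\DA$ be the direct sum of the spaces $\Hom(U_j,A_j)$ and of the full $\Hom$-spaces of all arrows. Forgetting the subspaces defines a proper map $\pi\colon Y\to\DA$. The fibre $\Sigma=\pi^{-1}(0)$ has the irreducible components
$$
\Sigma_z=P\times D_{z_1}\times\dots\times D_{z_m},\qquad z\in\{0,1\}^m.
$$
They have dimension $3m+\sum_vd(v)+\sum_f(2n(f)-1)$ and codimension $5m+2\sum_fn(f)$. So (N1) gives
\begin{equation}\label{eqn-half}
\dim Y=2\dim\Sigma.
\end{equation}
The variety $D_0\cup D_1$ is paved by $9$ affine spaces. Hence, over any field,
\begin{equation}\label{eqn-chi}
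\chi:=\dim H^*(\Sigma)=9^m\prod_v(d(v)+1)\prod_fn(f)2^{n(f)}.
\end{equation}
This number is even, as there is at least one form.

\subsection{The intersection form}
\begin{proposition}\label{prop-form}
The intersection number of $\Sigma_z$ and $\Sigma_{z'}$ in $Y$ is $(-1)^{m+|z|+|z'|}M(\CN)_{z,z'}$.
\end{proposition}

\begin{proof}
Both cycles lie in the zero section. So the number is the integral over $\Sigma_z$ of the class of $\Sigma_{z'}$ in $P\times\prod_jT_j$, multiplied by the Euler class of the bundle $Y$. Identify the variable $v$ with the hyperplane class of its projective space, and let $q_f$ and $t_{f,v}$ be the hyperplane classes of the other factors of $P$. The number of arrows is even, so the Euler class is
$$
\prod_{f,\,v\in f}(q_f+t_{f,v})(t_{f,v}+v)\prod_j(\kappa_j+a_j)(\kappa_j+a'_j)(\omega_j+b_j)(\eta_j+c_j).
$$
Integration over $l_{f,v}$ turns $(q_f+t_{f,v})(t_{f,v}+v)$ into $q_f+v$. Integration over $K_f$ takes the coefficient of $q_f^{n(f)-1}$, so it turns $\prod_{v\in f}(q_f+v)$ into $f$. Lemma \ref{lem-G} accounts for the factors $T_j$, and integration over the $l_v$ is the operation $\int$.
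\end{proof}

\subsection{The other fibres}
\begin{proposition}\label{prop-small}
The complement of the diagonal and of $\Sigma\times\Sigma$ in $Y\times_\DA Y$ has dimension less than $\dim Y$.
\end{proposition}

\begin{proof}
For a point of $Y\times_\DA Y$ we say that a distinguished subspace {\em agrees} if it is the same in both components. A variable $v$ agrees if $l_v$ does. We divide $Y\times_\DA Y$ into parts according to which subspaces agree and which $\tau_j$ vanish. Fix a non-empty part, and let $Q_j$ be the corresponding part for $T_j$.

Call an arrow {\em active} if the subspaces at both of its ends agree. The map attached to an active arrow varies in a line, and the map attached to any other arrow is zero. By (\ref{eqn-half}), our part has dimension $\dim Y-\delta$, where
$$
\delta=\sum_{v\text{ agrees}}d(v)+\sum_f\varepsilon_f+\sum_j\gamma_j
$$
and
\begin{align*}
\varepsilon_f&=(n(f)-1)[K_f\text{ agrees}]\\
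&\quad+\sum_{v\in f}\bigl([l_{f,v}\text{ agrees}]-\#\{\text{active arrows at }C_{f,v}\}\bigr),\\
\gamma_j&=6-\dim Q_j-\#\{\text{active arrows with index }j\}.
\end{align*}
If $K_f$ does not agree, then $\varepsilon_f$ is the number of $v\in f$ such that $l_{f,v}$ agrees and $v$ does not. If $K_f$ agrees, then $\varepsilon_f$ is $n(f)-1$ minus the number of active arrows $C_{f,v}\to V_v$. So $\varepsilon_f\ge-1$, with equality precisely if $K_f$, all $l_{f,v}$ and all $v\in f$ agree. In that case we call $f$ {\em saturated}.

Assume that $\delta\le0$. We have to show that the part lies in $\Sigma\times\Sigma$ or in the diagonal.

First suppose that some principal variable does not agree. By (N2), each saturated form is then $f_y$ for an auxiliary variable $y$ that agrees. Each active arrow with an index $j$ ends at an agreeing variable of capacity $2$, and different such arrows end at different variables. Hence
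\begin{align*}
\delta\ge{}&\#\{\text{agreeing principal variables}\}+\sum_j(6-\dim Q_j)\\
&+\#\{\text{agreeing auxiliary $y$ with $f_y$ not saturated}\}.
\end{align*}
By Lemma \ref{lem-pairs}(1), all $\tau_j$ vanish and no principal variable agrees. If $y$ were the first agreeing auxiliary variable, then $f_y$ would not be saturated, by (N1) and (N2). So no variable agrees, and $\delta=\sum_f\varepsilon_f$. Since $n(f)\ge 2$, the formulas for $\varepsilon_f$ now show that no $K_f$ and no $l_{f,v}$ agrees. So no arrow is active, and the part lies in $\Sigma\times\Sigma$.

Now suppose that all principal variables agree. Let $J$ be the set of auxiliary variables that do not agree. By (N1),
$$
\delta=\Bigl(\sum_f(\varepsilon_f+1)-|J|\Bigr)+\sum_j(\gamma_j+2).
$$
By Lemma \ref{lem-pairs}(2), each $\gamma_j+2$ is non-negative and vanishes only if $Q_j$ lies in the diagonal. For $y\in J$ the form $f_y$ is not saturated. If $J\ne\emptyset$, then by (N3) its last element occurs in a further form. This form is not saturated either, and by (N2) it is not among the $f_y$ with $y\in J$. That would give $\delta>0$. So $J=\emptyset$, all forms are saturated and all $Q_j$ lie in the diagonal. Hence the part lies in the diagonal.
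\end{proof}

\section{Schubert varieties}

In this section we identify $Y$ with the preimage of a transversal slice in a Bott--Samelson variety, and we deduce Theorem D.

\subsection{Parity sheaves}\label{subsec-parity}
Let $\DV$ be a vector space with an ordered basis of $N$ elements. Its variety of complete flags is the union of the Schubert cells $X_y^\circ$, $y\in S_N$, and we denote the coordinate flag in $X_y^\circ$ by $y$ as well. For a field $k$ let $\CE_y$ be the indecomposable self-dual parity sheaf that extends $k_{X_y^\circ}[\ell(y)]$ and is supported on the closure of this cell \cite{JMW}. The total dimension of the stalk of $\CE_w$ at $x$ is $\ph_{x,w}$ for $k=\DF_p$. For $k=\DQ$ the sheaf $\CE_w$ is the intersection complex, and this dimension is $h_{x,w}$.

Fix a sequence of types of partial flags that begins and ends with the complete type, and in which each type refines or coarsens its predecessor. Let $Z$ be the variety of sequences of flags of these types that start with the standard flag and are related by refining and coarsening. It is smooth, projective and irreducible. Its dimension is the sum, over all refinements, of the dimension of the variety of choices. The last flag defines a map $\varpi$ from $Z$ onto a Schubert variety $\overline{X_w^\circ}$, equivariant for the Borel subgroup. Here $w$ is the Demazure product of the longest elements of the parabolic subgroups of $S_N$ given by the types.

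A permutation $x\le w$ is a second ordering of the basis. Let $\Gamma_x$ be the group of all $g$ such that, for each basis vector $e$, the vector $ge-e$ is a combination of basis vectors that come after $e$ in both orderings. The map $g\mapsto gx$ identifies $\Gamma_x$ with the standard transversal slice $S_x$ to $X_x^\circ$. An open neighbourhood of $x$ is isomorphic to $X_x^\circ\times S_x$, compatibly with the cells, and its preimage in $Z$ is isomorphic to $X_x^\circ\times\varpi^{-1}(S_x)$. In particular, $\varpi^{-1}(S_x)$ is smooth and irreducible of dimension $\dim Z-\ell(x)$.

We use the following results from \cite[Sections 3 and 4.1]{JMW}.
\begin{enumerate}
\item[(P1)] The self-dual complex $\varpi_*k[\dim Z]$ is a direct sum of shifts of the $\CE_y$.
\item[(P2)] If $\varpi^{-1}(x)$ has half the dimension of $\varpi^{-1}(S_x)$, then $\CE_x$ occurs only without shift. Its multiplicity is the rank over $k$ of the intersection matrix, taken in $\varpi^{-1}(S_x)$, of the top-dimensional components of $\varpi^{-1}(x)$.
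\end{enumerate}

\subsection{Three moves}
Let $\DV$ be the direct sum of all the spaces $R_f$, $C_{f,v}$, $V_v$, $U_j$, $A_j$, $B_j$. Its dimension is the size $N$ of the network. Maps between these spaces are extended by zero to endomorphisms of $\DV$. The following construction is a block version of the parametrizations in \cite{MR}.

Fix a point of $Y$. A {\em position} consists of an element $g\in\GL(\DV)$ and an ordered decomposition of $\DV$ into {\em blocks}. Each block is either some $A_j$ or one of the spaces with a distinguished subspace. The partial sums of the blocks, refined by the distinguished subspaces, form a partial flag. Its image under $g$ is the {\em flag of the position}. Each of the following moves changes this flag by coarsenings and refinements whose types do not depend on the point of $Y$. The {\em cost} of a move is its contribution to $\dim Z$.

{\em Crossing.} Two adjacent blocks $X,X'$ are interchanged. We do this by interchanging their graded pieces, one adjacent pair at a time. For pieces of dimensions $r$ and $r'$, one member of the flag is forgotten and a new one is chosen in a Grassmannian of dimension $rr'$. So the cost is $\dim X\cdot\dim X'$.

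{\em Applying an arrow.} Suppose that the source of an arrow stands immediately before its target, and let $\varphi$ be its map. We replace $g$ by $g(1+\varphi)$. Since $\varphi$ kills the distinguished hyperplane and takes values in the distinguished line, only the member of the flag between these two changes. The cost is $1$.

{\em Splicing.} Suppose that $U_j$ stands immediately before $A_j\oplus B_j$. We replace these blocks by $U_j\oplus B_j$, $A_j$, and we replace $g$ by $g(1+\tau_j)$. Omitting $j$, $g$ and the preceding blocks, the relevant members of the old flag are $K\subset U\subset U\oplus H$. The definition of $T$ gives $K\subset(1+\tau)W\subset U\oplus H$. So we can replace $U$ by $(1+\tau)W$, then replace $U\oplus H$ by $(1+\tau)(U\oplus B)$, and then forget $K$. This yields the new flag, at cost $2$.

\subsection{The embedding}
\begin{proposition}\label{prop-embed}
One can construct in polynomial time a sequence of types and a permutation $x$ with the following property. There are a closed embedding $\DA\to S_x$ with $0\mapsto x$ and an isomorphism $Y\cong\varpi^{-1}(S_x)$ that identify $\pi$ with $\varpi$.
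\end{proposition}

\begin{proof}
Number the forms $f_1,f_2,\dots$. The initial position has $g=1$. Its blocks are first $R_{f_1},R_{f_2},\dots$, then for each $j$ the blocks
$$
U_j,\ V_{a_j},\ V_{a'_j},\ A_j\oplus B_j,\ V_{c_j},\ V_{b_j},
$$
and then the remaining $V_v$. In addition we insert immediately before each $V_v$ the blocks $C_{f,v}$, in decreasing order of $f$. Choose an ordered basis adapted to this order, with $A_j$ before $B_j$. The flag of the initial position arises from the standard flag by one coarsening and one refinement, at cost $\dim P+3m$. Now we make the following moves.
\begin{enumerate}
\item For each $v$, move the blocks $C_{f,v}$ one after the other to the place immediately before $V_v$, starting with the nearest, and apply $C_{f,v}\to V_v$ on arrival. This reverses their order.
\item With as few crossings as possible, move the blocks $C_{f,v}$ to the left until, for each $f$, they directly follow $R_f$. Keep the relative order of those with the same $f$. No two with the same $v$ cross, since after (1) they are in increasing order of $f$.
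\item For each $f$, move the blocks $C_{f,v}$ one after the other to the place immediately after $R_f$, starting with the nearest, and apply $R_f\to C_{f,v}$ on arrival.
\item For each $j$, apply $U_j\to V_{a_j}$, cross $V_{a_j}$ and $V_{a'_j}$, and apply $U_j\to V_{a'_j}$ and $A_j\oplus B_j\to V_{c_j}$. Move $A_j\oplus B_j$ next to $U_j$ and splice. Then move $V_{b_j}$ next to $U_j\oplus B_j$ and apply the last arrow. The resulting order is
$$
U_j\oplus B_j,\ V_{b_j},\ A_j,\ V_{a'_j},\ V_{a_j},\ V_{c_j}.
$$
\end{enumerate}
Let $x$ be the ordering of the basis that follows the final order of the blocks and reverses the initial order inside each final block. As a last step we forget the distinguished subspaces and refine to the complete flag $gx$. This costs $\sum_X\binom{\dim X}2$, summed over the final blocks. We have now defined a sequence of types and a morphism $\iota\colon Y\to Z$.

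No two basis vectors cross twice. So the inversions of $x$ are the pairs that have crossed, the $m$ pairs $(A_j,B_j)$, and the pairs inside a final block. Each arrow was applied once. Adding up the costs, we obtain
$$
\dim Z-\ell(x)=(\dim P+3m)+\#\{\text{arrows}\}+2m-m=\dim Y.
$$

The source of each arrow, and of each $\tau_j$, precedes the target in both orderings. So the final $g$ lies in $\Gamma_x$. The product that defines $g$ makes sense for every point of $\DA$. Its terms of degree greater than one lie in the spaces $\Hom(R_f,V_v)$ and $\Hom(U_j,V_{c_j})$. Hence all coordinates of $\DA$ occur as matrix entries of $g$, and $\DA\to\Gamma_x\cong S_x$ is a closed embedding.

It follows that $\iota$ maps $Y$ to $\varpi^{-1}(S_x)$, and this map is proper because $\pi$ is. It is injective, since the last flag determines the point of $\DA$, and the other flags then determine the distinguished subspaces. A proper injective morphism between smooth irreducible complex varieties of the same dimension is an isomorphism.
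\end{proof}

\subsection{The stalk at $x$}
\begin{proof}[Proof of Theorem D]
Take $x$ and $Z$ from Proposition \ref{prop-embed}. The Demazure product $w$ is computable in polynomial time. By Proposition \ref{prop-small} the map $\pi$ is generically injective. So $\dim Z=\ell(w)$, we have $x<w$, and $\CE_w$ occurs exactly once in $\varpi_*k[\dim Z]$.

Let $x<y<w$, and let $r$ be the dimension of $\varpi^{-1}(y)$. The part of $Y\times_\DA Y$ over $X_y^\circ\cap S_x$ has dimension $\ell(y)-\ell(x)+2r$. It does not meet $\Sigma\times\Sigma$, and it meets the diagonal in a subset that is not dense. So Proposition \ref{prop-small} gives $2r<\ell(w)-\ell(y)$. If a shift of $\CE_y$ occurred in (P1), then by self-duality $\varpi^{-1}(y)$ would have cohomology in a degree at least $\ell(w)-\ell(y)$. This is impossible.

Hence $\CE_w$ and $\CE_x$ are the only summands with a non-zero stalk at $x$. By (\ref{eqn-half}), (P2) and Proposition \ref{prop-form}, the multiplicity of $\CE_x$ is the rank of $M(\CN)$ over $k$. Taking stalks at $x$ for $k=\DF_p$ gives
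$$
\ph_{x,w}=\chi-2^m+\corank_{\DF_p}M(\CN).
$$
For $k=\DQ$ the stalk of $\CE_w$ at $x$ vanishes in degree $-\ell(x)$. So in this case the multiplicity of $\CE_x$ is the dimension of the top cohomology of $\Sigma$, which is $2^m$. Hence $h_{x,w}=\chi-2^m$, and this is even by (\ref{eqn-chi}).
\end{proof}

\section{Computations in polynomial space}

It is known that the singularity of a matrix described by a circuit is $\PSPACE$-complete (cf.~\cite{GKP}). We need a version for local matrices that holds over all fields at once.

\subsection{A walk on the cube}
\begin{lemma}\label{lem-walk}
Let $\CL$ be a language in $\PSPACE$. From a word $\zeta$ one can compute in polynomial time a circuit for a local matrix $M$ whose corank over every field is $[\zeta\in\CL]$.
\end{lemma}

\begin{proof}
Fix a machine that decides $\CL$. Encode its configurations on the input $\zeta$ by $r$ bits, with $r$ polynomial in the length of $\zeta$. The successor function is computable in polynomial time, and we let it fix all halting configurations and all invalid strings. The machine halts within $2^r-1$ steps. Let $u\in\{0,1\}^{2r}$ consist of a configuration and a binary counter. If the counter is less than $2^r-1$, let $u^+$ arise from $u$ by performing one step and increasing the counter. Otherwise $u^+$ is undefined.

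Set $m=4r+2$ and write the points of $\{0,1\}^m$ as $z=(u,u',i,o)$ with bits $i,o$. We define a partial map $\sigma$ that flips one bit. It is undefined for $o=1$. For $o=0$ the rules are as follows.
\begin{itemize}
\item If $i=0$ and $u^+$ is defined, flip the first bit of $u'$ that differs from $u^+$. If there is none, flip $i$.
\item If $i=1$, flip the first bit of $u$ that differs from $u'$. If there is none, flip $i$.
\item If $i=0$ and $u^+$ is undefined, then $\sigma(z)$ is undefined if the configuration in $u$ is accepting. Otherwise flip $o$.
\end{itemize}
From any point with $i=1$ and $o=0$ the iteration of $\sigma$ reaches $i=0$. From $(u,u',0,0)$ it reaches $(u^+,u^+,0,0)$ whenever $u^+$ is defined. So it stops, wherever it starts. Let $z_0=(u_0,u_0,0,0)$, where $u_0$ is the initial configuration with counter $0$. The walk $z_0,z_1,\dots,z_t$ from this point ends in a point $(u,u,0,o)$, with $o=0$ precisely if $\zeta\in\CL$. Each step changes the parity of $|z|$, so $t$ is even if and only if $\zeta\in\CL$.

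Let $e_z$ be the standard column vectors, with $e_{\sigma(z)}=0$ if $\sigma(z)$ is undefined. Set
$$
M=\sum_z(-1)^{|z|}(e_z-e_{\sigma(z)})(e_z-e_{\sigma(z)})^{\mathsf T}-e_{z_0}e_{z_0}^{\mathsf T}.
$$
This matrix is local. An entry in row $z$ is computed in polynomial time by evaluating $\sigma$ at $z$ and its $m$ neighbours.

The linear map $e_z\mapsto e_z-e_{\sigma(z)}$ is unipotent, and it sends $\xi=e_{z_0}+\dots+e_{z_t}$ to $e_{z_0}$. So $M$ is congruent over $\DZ$ to $J-\xi\xi^{\mathsf T}$, where $J$ is the diagonal matrix with entries $(-1)^{|z|}$. Over any field, a vector in the kernel of this matrix is a multiple of $J\xi$, and $J\xi$ lies in the kernel if and only if $\xi^{\mathsf T}J\xi=1$. Finally, $\xi^{\mathsf T}J\xi=\sum_{i=0}^t(-1)^i=[t\text{ is even}]$.
\end{proof}

\subsection{Hardness of $p$-Kazhdan--Lusztig polynomials}
\begin{theorem}\label{thm-hard}
Let $\CL\in\PSPACE$. There is a polynomial $q$ with the following property. Given a word $\zeta$ of length $n$ and a prime $p$, one can compute, in time polynomial in $n$ and $p$, an integer $N\le q(n)\log_2p$ and $x,w\in S_N$ such that $h_{x,w}$ is even and
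$$
\ph_{x,w}=h_{x,w}+[\zeta\in\CL].
$$
In particular, for each fixed prime $p$ it is $\PSPACE$-hard to decide whether $\ph_{x,w}$ is odd, and to decide whether $\ph_{x,w}\ne h_{x,w}$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem-walk}, then Theorem C, and then Theorem D.
\end{proof}

\section{Representations of general linear and symmetric groups}

It remains to pass to representations and to prove the upper bound.

\subsection{Three known identities}
The number $[\Delta(\lambda):L(\mu)]$ does not depend on the rank of the group, as long as both modules are defined. Let $\rho_n=(n-1,\dots,1,0)$, and let $\lambda'$ be the transpose of $\lambda$. We use the following results.
\begin{enumerate}
\item[(R1)] (Soergel \cite{So}, stated in the language of \cite{JMW}.) Let $p>N$, and put $\lambda_x=(p-1)\rho_N+x\rho_N$ for $x\in S_N$. Then $[\Delta(\lambda_x):L(\lambda_w)]=\ph_{x,w}$.
\item[(R2)] (James \cite{J1}.) If $\mu$ is $p$-regular, then $[S^\lambda:D^\mu]=[\Delta(\lambda'):L(\mu')]$.
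\item[(R3)] (Erdmann \cite{E}.) For a partition $\nu$ of $d$ let $t(\nu)$ be the $p$-regular partition $p\nu'+(p-1)\rho_d$. Then $[\Delta(\lambda):L(\mu)]=[S^{t(\lambda)}:D^{t(\mu)}]$.
\end{enumerate}

\subsection{Characters}
\begin{lemma}\label{lem-upper}
The weight multiplicities $\dim L(\lambda)_\mu$ can be computed in polynomial space.
\end{lemma}

\begin{proof}
We work with $\GL_d$. By \cite[Theorem D]{F}, the module $L(\lambda)$ is the simple object of Section \ref{subsec-A2} for the relations
$$
E_{\alpha,m}F_{\alpha,n}=\sum_{r\ge0}\binom{\langle\nu,\alpha^\vee\rangle+m-n}{r}F_{\alpha,n-r}E_{\alpha,m-r}
$$
on vectors of weight $\nu$. So $\dim L(\lambda)_\mu$ is the rank over $\DF_p$ of the Gram matrix of all $F$-monomials of degree $\mu-\lambda$. As $\lambda-\mu$ has height at most $d^2$, such a monomial is described by polynomially many bits. An entry of the Gram matrix is obtained by moving all $E$-operators to the right. This is a recursion of polynomial depth, so it needs polynomial space.

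By Mulmuley's parallel algorithm \cite{M}, the rank of an $s\times s$ matrix over $\DF_p$ can be computed in space polynomial in $\log s$ and $\log p$. We run this algorithm and recompute each entry when it is requested.
\end{proof}

Consider the matrices $\mathbf K=(\dim\Delta(\lambda)_\mu)$, $\mathbf C=(\dim L(\lambda)_\mu)$ and $\mathbf D=([\Delta(\lambda):L(\mu)])$, indexed by the partitions of $d$. They are unitriangular for the dominance order, and $\mathbf K=\mathbf D\mathbf C$. Chains in this order have length at most $d^2$. Hence
\begin{equation}\label{eqn-inv}
\mathbf D=\mathbf K\sum_{i=0}^{d^2}(1-\mathbf C)^i.
\end{equation}
The entries of $\mathbf K$ count semistandard tableaux, so they lie in $\GapP$.

\subsection{Decomposition numbers}
\begin{proof}[Proof of Theorem A]
Equation (\ref{eqn-inv}) writes each entry of $\mathbf D$ as a sum of exponentially many products, each with polynomially many factors of polynomial bit length. Together with Lemma \ref{lem-upper} and (R2), this shows that both kinds of decomposition numbers can be computed in polynomial space.

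Let $\CL\in\PSPACE$, let $\zeta$ be a word of length $n$, and let $q$ be as in Theorem \ref{thm-hard}. Let $p$ be the least prime with $p>(q(n)\log_2p)^2$. It is polynomially bounded by Bertrand's postulate, so we can find it in polynomial time. Theorem \ref{thm-hard} yields $x,w\in S_N$ with $N^2<p$. Then $\lambda_x$ and $\lambda_w$ are partitions of $d=p\binom N2<p^2$. By (R1) and (R3),
\begin{equation}\label{eqn-final}
[S^{t(\lambda_x)}:D^{t(\lambda_w)}]=[\Delta(\lambda_x):L(\lambda_w)]=\chi-2^m+[\zeta\in\CL].
\end{equation}
All partitions here have polynomial size, and $\chi-2^m$ is even. This gives both reductions.
\end{proof}

\begin{proof}[Proof of Theorem B]
We use the closure properties of $\GapP$ from \cite{FFK}. If the weight multiplicities lie in $\GapP$, then so do the numbers $[\Delta(\lambda):L(\mu)]$, by (\ref{eqn-inv}). So suppose that one of the two kinds of decomposition numbers lies in $\GapP$, and let $\CL\in\PSPACE$. By (\ref{eqn-chi}), the number $\chi-2^m$ is computable from $\zeta$ in polynomial time. So (\ref{eqn-final}) shows that the function $\zeta\mapsto[\zeta\in\CL]$ lies in $\GapP$. The set on which a function in $\GapP$ is positive belongs to $\PP$. Hence $\PSPACE\subset\PP$, and the opposite inclusion always holds.
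\end{proof}

\begin{thebibliography}{JMW}

\bibitem[E]{E} K.~Erdmann, {\em Decomposition numbers for symmetric groups and composition factors of Weyl modules}, J.~Algebra {\bf 180} (1996), 316--320.

\bibitem[FFK]{FFK} S.~Fenner, L.~Fortnow, S.~Kurtz, {\em Gap-definable counting classes}, J.~Comput.~System Sci.~{\bf 48} (1994), 116--148.

\bibitem[F]{F} P.~Fiebig, {\em Representations and binomial coefficients}, arXiv preprint, October 2023.

\bibitem[GKP]{GKP} B.~Grenet, P.~Koiran, N.~Portier, {\em On the complexity of the multivariate resultant}, J.~Complexity {\bf 29} (2013), 142--157.

\bibitem[HW]{HW} X.~He, G.~Williamson, {\em Soergel calculus and Schubert calculus}, Bull.~Inst.~Math.~Acad.~Sin.~(N.S.) {\bf 13} (2018), 317--350.

\bibitem[IPP]{IPP} C.~Ikenmeyer, I.~Pak, G.~Panova, {\em Positivity of the symmetric group characters is as hard as the polynomial time hierarchy}, Int.~Math.~Res.~Not.~(2024).

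\bibitem[J1]{J1} G.~James, {\em The decomposition of tensors over fields of prime characteristic}, Math.~Z.~{\bf 172} (1980), 161--178.

\bibitem[J2]{J2} G.~James, {\em The decomposition matrices of $\GL_n(q)$ for $n\le10$}, Proc.~London Math.~Soc.~(3) {\bf 60} (1990), 225--265.

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner, G.~Williamson, {\em Parity sheaves}, J.~Amer.~Math.~Soc.~{\bf 27} (2014), 1169--1212.

\bibitem[KS]{KS} M.~Kashiwara, Y.~Saito, {\em Geometric construction of crystal bases}, Duke Math.~J.~{\bf 89} (1997), 9--36.

\bibitem[L]{L} G.~Lusztig, {\em Some problems in the representation theory of finite Chevalley groups}, Proc.~Sympos.~Pure Math.~{\bf 37} (1980), 313--317.

\bibitem[MR]{MR} B.~R.~Marsh, K.~Rietsch, {\em Parametrizations of flag varieties}, Represent.~Theory {\bf 8} (2004), 212--242.

\bibitem[M]{M} K.~Mulmuley, {\em A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica {\bf 7} (1987), 101--104.

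\bibitem[P]{P} I.~Pak, {\em What is a combinatorial interpretation?}, in Open Problems in Algebraic Combinatorics, Proc.~Sympos.~Pure Math.~{\bf 110} (2024).

\bibitem[RW]{RW} S.~Riche, G.~Williamson, {\em Tilting modules and the $p$-canonical basis}, Ast\'erisque {\bf 397} (2018).

\bibitem[Sh]{Sh} A.~Shpilka, {\em Affine projections of symmetric polynomials}, J.~Comput.~System Sci.~{\bf 65} (2002), 639--659.

\bibitem[So]{So} W.~Soergel, {\em On the relation between intersection cohomology and representation theory in positive characteristic}, J.~Pure Appl.~Algebra {\bf 152} (2000), 311--335.

\bibitem[Sp]{Sp} L.~Speyer, {\em The minimal counterexample to James's conjecture}, preprint (2026), {\tt arXiv:2601.08218}.

\bibitem[V]{V} L.~G.~Valiant, {\em Completeness classes in algebra}, Proc.~11th ACM Symposium on Theory of Computing (1979), 249--261.

\bibitem[W1]{W1} G.~Williamson, {\em Schubert calculus and torsion explosion}, with an appendix by A.~Kontorovich, P.~J.~McNamara and the author, J.~Amer.~Math.~Soc.~{\bf 30} (2017), 1023--1046.

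\bibitem[W2]{W2} G.~Williamson, {\em On torsion in the intersection cohomology of Schubert varieties}, J.~Algebra {\bf 475} (2017), 207--228.

\end{thebibliography}
\end{document}
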